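\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Erd\H os's conjecture on Carmichael numbers]{Erd\H os's conjecture on Carmichael numbers, with progressions and short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H os conjectured in 1956 that there are $X^{1-o(1)}$ Carmichael numbers up to $X$. We prove that this follows from the abundance of primes $p$ with $p-1$ smooth, with no information about primes in arithmetic progressions. Combined with OpenAI's recent theorem on smooth shifted primes, this proves the conjecture. Using two further recent theorems of OpenAI, we show that every residue class containing a Carmichael number contains $X^{1-o(1)}$ of them up to $X$, and that Carmichael numbers occur in $(X,X+X^{1/2+\eps}]$ for all large $X$.
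\end{abstract}
\maketitle

\section{Introduction}

By Korselt's criterion, a composite $n$ is a Carmichael number if and only if it is squarefree and $p-1\mid n-1$ for every prime $p\mid n$. Let $C(X)$ count the Carmichael numbers up to $X$, and let $C(X;M,a)$ count those that are $a\bmod M$. Write $P^+(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$, with $P^+(1)=1$ and $P^-(1)=\infty$.

\subsection*{Previous results}
Erd\H os \cite{Er} conjectured that $C(X)=X^{1-o(1)}$. Shanks asked for even one $X$ with $C(X)>\sqrt X$; see \cite{GP}.

Alford, Granville and Pomerance \cite{AGP} proved $C(X)>X^{2/7}$ for large $X$. Their exponent is a product $EB$. Here $E$ is such that many primes have $P^+(p-1)\le p^{1-E}$, and $B<5/12$ is an exponent of distribution for primes in progressions. Harman \cite{Ha} replaced $5/12$ by $0.4736$, and Lichtman \cite{Li} improved $E$ to obtain $C(X)>X^{0.3389}$. OpenAI \cite{O1,O2} has now shown that $E$ can be arbitrarily close to $1$. In these arguments that gives exponents up to $0.4736$, and even the generalized Riemann hypothesis supplies only $B<1/2$. The full conjecture was known under unproved hypotheses on primes in progressions \cite{AGP,Wr2}.

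For $(a,M)=1$, Wright \cite{Wr1}, following Matom\"aki \cite{Ma}, proved that $C(X;M,a)\to\infty$. He remarked that the bound $X^{1-o(1)}$ was ``probably a long way off''. Matom\"aki obtained the exponent $1/5$ when $a$ is a quadratic residue. Larsen \cite{La2} determined which classes contain Carmichael numbers and obtained the exponent $1/168-\eps$ in each of them.

For short intervals, Larsen \cite{La1} proved that there is a Carmichael number in $[X,X+X(\log X)^{-1/2+\eps}]$ for large $X$.

\subsection*{New results}
Our central result is unconditional. The deepest fact used in its proof is Weil's bound for character sums.

\begin{theorem}\label{t1}
Let $0<\delta\le 2^{-500}$ and $x\ge x_0(\delta)$. Let $P_0$ be any set of at least $x^{1-\delta}$ primes $p\le x$ with $P^+(p-1)\le x^\delta$. Put $X=x^{(1+\delta)x^{30\delta}}$. Then at least $X^{1-40\delta}$ Carmichael numbers up to $X$ have all their prime factors in $P_0$.
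\end{theorem}

The remaining theorems use the following results.
\begin{itemize}
\item[(A)] \cite[Theorem 1.2]{O1}. For each fixed $\delta>0$ there are at least $x^{1-o(1)}$ primes $p\in(2x,5x]$ with $P^+(p-1)\le x^\delta$.
\item[(B)] The Type II estimate of \cite[\S3]{O2}, stated in Section \ref{sAP}.
\item[(C)] \cite{O3}. No Dirichlet $L$-function vanishes in $\Re s>7/8$.
\end{itemize}
These come from preprints of September 2026. We use them as stated and have not reverified their proofs, so we record which theorem uses which.

\begin{theorem}[uses (A)]\label{t2}
We have $C(X)=X^{1-o(1)}$. For any fixed finite set of bases, $X^{1-o(1)}$ of the Carmichael numbers up to $X$ are strong pseudoprimes to all these bases.
\end{theorem}

\begin{theorem}[uses (B)]\label{t3}
If the class $a\bmod M$ contains a Carmichael number or an odd prime, then $C(X;M,a)=X^{1-o(1)}$. In particular this holds whenever $(a,M)=1$.
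\end{theorem}

\begin{theorem}[uses (A) and (C)]\label{t4}
Let $0<\eps<1/2$. If $X$ is large and $X^{1/2+\eps}\le Y\le X$, then $(X,X+Y]$ contains at least $YX^{-\eps}$ Carmichael numbers. Using (B) in place of (A), the same holds within each fixed class covered by Theorem \ref{t3}.
\end{theorem}

We do not obtain an explicit rate for the terms $o(1)$.

\subsection*{The method}
We return to Erd\H os's original construction. Take many primes $p\le x$ with $p-1$ dividing a smooth number $Q$, and count the subsets whose product is $1\bmod Q$. The obstruction is a character mod $Q$ of huge order whose values on these primes lie in a tiny arc. In \cite{AGP} it is avoided by using only primes $dk+1$ with one fixed $k$, which causes the loss of the factor $B$.

We exclude the obstruction directly. Such a character has a power whose sum over the primes is large. We thin out $Q$ at random, keeping each prime factor $\ell$ with probability $\ell^{-\delta}$, so that a conductor $q$ survives with probability about $q^{-\delta}$. This also thins our set of primes by a factor $x^{-\delta}$. We must therefore deal with all characters whose prime sums exceed $x^{1-O(\delta)}$. The large sieve bounds the number of these with conductor up to $q$ by $q^{c\delta}$ with $c>1$, which is not enough. But all our conductors are smooth, and for smooth conductors the Graham--Ringrose estimate \cite{GR} and the Hal\'asz--Montgomery method give $c<1$.

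Using short-sum estimates in this way to count large values goes back to Hal\'asz and Tur\'an \cite{HT}. Passing to a subgroup in which subset products equidistribute is a device from \cite{BS,Ma,La2}. Reaching a residue class through a fixed divisor is Larsen's idea \cite{La2}. Section \ref{sSI} borrows from the study of smooth numbers in short intervals, as in \cite{So}.

\section{Character sums to smooth moduli}

The letters $p$ and $\ell$ always denote primes. Call $q$ \emph{$N$-tame} if $q=sd$, where $(s,d)=1$, $s\le N^{1/8}$, $d$ is squarefree and $P^+(d)\le N^{1/8}$. Divisors of $N$-tame numbers are $N$-tame. The next lemma is a form of the Graham--Ringrose estimate. We include a proof.

\begin{lemma}\label{GR}
Put $\kappa=2^{-486}$ and let $N$ be large. If $\chi$ is a nonprincipal character to an $N$-tame modulus $q\le N^{60}$, then $|\sum_{n\le N}\chi(n)|\le N^{1-\kappa}$.
\end{lemma}

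\begin{proof}
If the primitive character $\chi^*$ induces $\chi$, the sum equals
\[
\sum_{e\mid q}\mu(e)\chi^*(e)\sum_{n\le N/e}\chi^*(n),
\]
and $q$ has $N^{o(1)}$ divisors. So it suffices to prove $\sum_{n\le N'}\chi(n)\ll N^{1-2\kappa}$ for primitive $\chi$ and $N'\le N$. By periodicity we may assume $q>N^{1/2}$.

Put $k=480$. Grouping $s$ and the prime factors of $d$ greedily, write $q=q_0q_1\cdots q_k$ with pairwise coprime factors $q_i\le N^{1/4}$, where $q_0$ is squarefree and $q_0>N^{1/8}$. Some of the other factors may equal $1$. Correspondingly $\chi=\psi\chi_1\cdots\chi_k$, with $\psi$ primitive mod $q_0$. For $h$ uniform in $\{1,\dots,q_0\}^k$,
\[
\sum_{n\le N'}\chi(n)=\sum_{n\le N'}A_n+O(N^{1/2}),\qquad A_n=\E_h\,\chi(n+h_1q_1+\dots+h_kq_k).
\]
The factor involving $\chi_i$ does not depend on $h_i$. Applying Cauchy--Schwarz once for each $i$ removes that factor and duplicates $h_i$. Since $(q_i,q_0)=1$ for $i\ge1$, we obtain
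\[
|A_n|^{2^k}\le \E_{v,u_1,\dots,u_k\bmod q_0}\prod_{I\subseteq\{1,\dots,k\}}\psi_I\Big(v+\sum_{i\in I}u_i\Big),
\]
where $\psi_I=\psi$ for even $|I|$ and $\psi_I=\overline\psi$ for odd $|I|$.

The right side is a product of similar averages modulo the primes $\ell\mid q_0$. The probability that some nonempty subsum of the $u_i$ vanishes mod $\ell$ is at most $2^k/\ell$. Otherwise the sum over $v$ is a nonprincipal character sum of a polynomial with at most $2^k$ distinct roots and a simple root at $0$. By Weil's bound \cite[Chapter 11]{IK} it has modulus at most $2^k\sqrt\ell$. Thus
\[
|A_n|^{2^k}\le\prod_{\ell\mid q_0}2^{k+1}\ell^{-1/2}\ll q_0^{-1/4}\le N^{-1/32},
\]
and so $A_n\ll N^{-2\kappa}$.
\end{proof}

\section{Good moduli}

From now on $0<\delta\le2^{-500}$ is fixed, and $x$ is large in terms of all fixed parameters. Put
\[
U=x^\delta,\qquad J=\lceil U^6\rceil,\qquad \LL=\log x,\qquad \RR=\{p:\sqrt x<p\le x\}.
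\]
No prime of $\RR$ divides an $x$-tame number. Call a character $\chi$ to an $x$-tame modulus \emph{exceptional} if
\[
\Big|\sum_{p\in\RR}\chi(p)\Big|\ge xU^{-6}.
\]
This property depends only on the primitive character inducing $\chi$.

\begin{lemma}\label{few}
Let $Q$ be $x$-tame and let $1\le j\le U$ be an integer. At most $2U^{13j}$ exceptional characters mod $Q$ have conductor at most $x^{30j}$.
\end{lemma}

\begin{proof}
Let $\chi_1,\dots,\chi_R$ be the primitive characters inducing them, and put $N=x^j$. For $i\ne i'$, the product $\chi_i\overline{\chi_{i'}}$ is a nonprincipal character modulo the least common multiple of the two conductors. This modulus is at most $N^{60}$, and it is $N$-tame because it divides $Q$. So Lemma \ref{GR} applies to it.

Let $b_n$ count the ordered representations of $n$ as a product of $j$ primes of $\RR$. Then $\sum b_n^2\le j!\,N\le N^{1+\delta}$ and $|\sum_{n\le N} b_n\chi_i(n)|\ge N^{1-6\delta}$. For suitable $c_i$ of modulus $1$, Cauchy--Schwarz gives
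\[
R^2N^{2-12\delta}\le\Big|\sum_{n\le N}b_n\sum_ic_i\chi_i(n)\Big|^2\le N^{1+\delta}\big(RN+R^2N^{1-\kappa}\big).
\]
Hence $R\le N^{13\delta}+RN^{13\delta-\kappa}\le N^{13\delta}+R/2$.
\end{proof}

Call $Q$ \emph{good} if it is $x$-tame, $Q\le e^{2U}$, and every exceptional character mod $Q$ has conductor at most $x^{30}$. Divisors of good numbers are good.

\begin{lemma}\label{random}
Let $s\le x^{1/8}$, and let $\mathcal S$ be a set of primes $\ell\le U$ not dividing $s$. Select each $\ell\in\mathcal S$ independently with probability $\ell^{-\delta}$, and let $Q$ be $s$ times the product of the selected primes. Then $Q$ is good with probability at least $1-U^{-2}$.
\end{lemma}

\begin{proof}
The number $Q_0=s\prod_{\ell\in\mathcal S}\ell$ is $x$-tame, and $Q_0\le e^{2U}$ by Chebyshev's bound. A divisor $q>x^{30}$ of $Q_0$ satisfies $x^{30(j-1)}<q\le x^{30j}$ for some $2\le j\le U$. It divides $Q$ with probability $(q/(q,s))^{-\delta}\le U^{1-30(j-1)}$. By Lemma \ref{few} for $Q_0$, the probability that $Q$ is not good is at most
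\[
\sum_{j\ge2}2U^{13j+1-30(j-1)}=2\sum_{j\ge2}U^{31-17j}\le U^{-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{arc}
Let $Q$ be good, and let $B\subseteq\RR$ with $|B|\ge xU^{-5}/4$.
\begin{enumerate}
\item[(i)] If $\chi\bmod Q$ satisfies $|\chi(p)-1|\le1/(2J^2)$ on $B$, then $\chi$ has order less than $J^2$.
\item[(ii)] At most $U^{19}$ characters mod $Q$ are identically $1$ on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $B\subseteq\Omega$ and $|\Omega|\le x$. Let $f$ be a function of modulus $1$ on $\Omega$ with $|f-1|\le1/(2J)$ on $B$. Then $|\sum_\Omega f^j|\ge xU^{-6}$ for some $1\le j<J$. Indeed, otherwise
\[
\frac{|B|J^2}4\le\sum_\Omega\Big|\sum_{j=1}^Jf^j\Big|^2\le Jx+J^2xU^{-6}\le2J^2xU^{-6},
\]
contrary to the size of $B$.

Apply this first with $\Omega=\RR$ and $f=\chi$. Some $\chi^j$ with $1\le j<J$ is exceptional. It is therefore induced by a character $\psi$ to a modulus $q\mid Q$ with $q\le x^{30}$. On $B$ we have $|\psi-1|\le1/(2J)$. Apply the observation again with $\Omega=\{n\le x:(n,q)=1\}$ and $f=\psi$. For some $1\le i<J$,
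\[
\Big|\sum_{n\le x}\psi^i(n)\Big|\ge xU^{-6}>x^{1-\kappa}.
\]
By Lemma \ref{GR}, $\psi^i$ is principal. Hence so is $\chi^{ij}$.

(ii) These characters form a group $\GG$, so $\sum_{\chi\in\GG}\chi(p)\ge0$ for every $p$. By Lemma \ref{few} with $j=1$, at most $2U^{13}$ of them are exceptional. Thus
\[
|\GG||B|\le\sum_{\chi\in\GG}\sum_{p\in\RR}\chi(p)\le2U^{13}x+|\GG|xU^{-6},
\]
which gives the bound.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Call $(Q,P)$ a \emph{robust pair} if $Q$ is good, $P\subseteq\RR$, $|P|\ge xU^{-5}/2$, and the following holds.
\begin{itemize}
\item[$(*)$] A character mod $Q$ that is not constant on $P$ takes each value on at most $(1-U^{-2})|P|$ elements of $P$.
\end{itemize}
If $(*)$ fails, we can \emph{prune} $P$, replacing it by the offending level set. This removes at most $U^{-2}|P|$ elements. It also strictly shrinks the subgroup of $(\mathbb Z/Q\mathbb Z)^\times$ generated by the quotients $p/p'$ with $p,p'\in P$. So at most $\log_2Q\le3U$ successive prunings are possible, and together they remove a proportion at most $3/U$ of $P$.

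A \emph{$P$-product} is a product of at least two distinct primes of $P$. We write $\langle P\rangle$ for the subgroup of $(\mathbb Z/Q\mathbb Z)^\times$ generated by $P$.

\begin{proposition}\label{count}
Let $(Q,P)$ be a robust pair, $h\in\langle P\rangle$, and $X=x^{(1+\delta)U^{30}}$. At least $X^{1-40\delta}$ $P$-products $n\le X$ satisfy $n\equiv h\pmod Q$.
\end{proposition}

\begin{proof}
Let $\chi\bmod Q$ be not identically $1$ on $P$. We claim that
\begin{equation}\label{gap}
\sum_{p\in P}|1-\chi(p)|^2\ge U^{-26}|P|.
\end{equation}
This is clear if $|1-\chi(p)|>1/(2J^2)$ on at least half of $P$. Otherwise $\chi$ has order less than $J^2$ by Lemma \ref{arc}(i), so each value other than $1$ is at distance at least $4/J^2$ from $1$. By $(*)$, at least $U^{-2}|P|$ primes of $P$ give such a value. Since $J\le2U^6$, \eqref{gap} follows.

Put $t=U^{30}$ and $\rho=t/|P|\le1/2$. Form a random set $S\subseteq P$ by including each prime independently with probability $\rho$, and let $n$ be its product. For $|\zeta|=1$ we have $|1-\rho+\rho\zeta|^2=1-\rho(1-\rho)|1-\zeta|^2$. So for $\chi$ as above,
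\[
|\E\chi(n)|=\prod_{p\in P}|1-\rho+\rho\chi(p)|\le\exp\Big(-\frac\rho4\sum_{p\in P}|1-\chi(p)|^2\Big)\le e^{-U^4/4}.
\]
Every character of $\langle P\rangle$ extends to a character mod $Q$. Orthogonality on $\langle P\rangle$ therefore gives $\Pr(n\equiv h)\ge1/Q-e^{-U^4/4}$. Chernoff's inequality gives $\Pr(||S|-t|>\delta t)\le2e^{-\delta^2t/3}$. Hence, with probability at least $e^{-3U}$, both $n\equiv h$ and $||S|-t|\le\delta t$.

Each such set $S$ has product at most $X$ and occurs with probability at most $\rho^{(1-\delta)t}$. The number of these sets is therefore at least
\[
e^{-3U}(xU^{-35}/2)^{(1-\delta)t}\ge x^{(1-37\delta)t}\ge X^{1-40\delta}.\qedhere
\]
\end{proof}

\begin{proposition}\label{pair}
If $P_0$ is as in Theorem \ref{t1}, there is a robust pair $(Q,P)$ with $P\subseteq P_0$ and $p-1\mid Q$ for all $p\in P$.
\end{proposition}

\begin{proof}
For $p\in P_0\cap\RR$ write $p-1=s_pu_p$, where $s_p$ is powerful, $u_p$ is squarefree and $(s_p,u_p)=1$. The sum of $s^{-2/3}$ over powerful $s$ converges. So for some $s$, the set $P_1=\{p\in P_0\cap\RR:s_p=s\}$ has size $\gg xU^{-1}s^{-2/3}$. Also $|P_1|\le x/s$. It follows that $s\ll U^3$ and $|P_1|\gg xU^{-3}$.

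Choose $Q$ as in Lemma \ref{random}, with $\mathcal S$ the set of all primes $\ell\le U$ not dividing $s$. For $p\in P_1$ we have $\Pr(p-1\mid Q)=u_p^{-\delta}\ge U^{-1}$. Hence
\[
\E\big[1_{Q\text{ good}}\,\#\{p\in P_1:p-1\mid Q\}\big]\ge(U^{-1}-U^{-2})|P_1|\ge xU^{-5}.
\]
Fix a good $Q$ for which $\{p\in P_1:p-1\mid Q\}$ has at least $xU^{-5}$ elements. Prune this set until $(*)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For the pair in Proposition \ref{pair}, every $P$-product $n\equiv1\pmod Q$ satisfies Korselt's criterion. Apply Proposition \ref{count} with $h=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By (A) at $x/5$, there are $x^{1-o(1)}$ primes $p\le x$ with $P^+(p-1)\le x^\delta$. Every large $X$ equals $x^{(1+\delta)x^{30\delta}}$ for some large $x$. Thus $C(X)\ge X^{1-40\delta}$ for large $X$, and $\delta$ can be arbitrarily small.

Given bases $b_1,\dots,b_r$, first restrict to primes for which the $2$-adic valuation of the order of each $b_i\bmod p$ has a fixed value. By the pigeonhole principle this loses only a factor $O(\LL^r)$. A Carmichael number composed of such primes is a strong pseudoprime to each $b_i$.
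\end{proof}

\section{Arithmetic progressions}\label{sAP}

Statement (A) does not suffice here, since the primes it supplies might all be $1\bmod M$. We first derive a refinement.

\begin{proposition}\label{rough}
There are $\gg_\delta x/\LL^2$ primes $p=2u+1\le x$ such that all prime factors of $u$ lie in $(\LL^{100},x^\delta]$.
\end{proposition}

\subsection*{Two quoted estimates}
Put $W=\exp(\LL^{0.24})$ and $V(\xi)=\prod_{\ell\le\xi}(1-1/\ell)$. Fix $0.1<a_1<\dots<a_K<0.2$. Let $\mathcal P_i$ be the set of primes in $[\exp(\LL^{a_i}),\exp(2\LL^{a_i})]$, and let $V_i=\sum_{\ell\in\mathcal P_i}1/\ell=\log2+o(1)$. Let $\omega_i(h)$ count the primes of $\mathcal P_i$ dividing $h$. Define the bounded weight
\[
\WW(h)=\prod_{i=1}^K2^{1-\omega_i(h)}\,\omega_i(h)/V_i.
\]
We use this special case of the ``one-sided marked Type II estimate'' of \cite[\S3]{O2}.

\medskip\noindent\textbf{(B)} \emph{Fix $\nu>0$, and let $K$ be sufficiently large in terms of $\nu$. Suppose that $|F|\le1$ and that $F(\ell h)=F(h)$ for all $h$ and all $\ell\in\bigcup_i\mathcal P_i$. Let $H_1,H_2\ge x^\nu$ with $H_1H_2=x$, and let $I\subseteq[H_1,2H_1]$ be an interval. Let $|\beta_k|\le1$ be supported on $k\in[H_2,2H_2]$ with $P^-(k)>W$. Then}
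\[
\sum_{m\in I}\sum_k\Big(1_{m\text{ prime}}-\frac{1_{P^-(m)>W}}{V(W)\log m}\Big)\beta_k\,F(mk-1)\WW(mk-1)\ll x\LL^{-12}.
\]

We also use a theorem of Fouvry and Radziwi\l\l\ \cite[Corollary 1.1]{FR}. After summing over dyadic ranges, it gives the following.

\medskip\noindent\textbf{(FR)} \emph{Let $\alpha$ be bounded and put $c(h)=\sum_{h=\ell m,\ \ell\in\mathcal P_1}\alpha(m)$. For each fixed $A$,}
\[
\sum_{d\le x^{0.504}}\Big|\sum_{\substack{x<h\le2x\\h\equiv-1\ (d)}}c(h)-\frac1{\varphi(d)}\sum_{\substack{x<h\le2x\\(h,d)=1}}c(h)\Big|\ll x\LL^{-A}.
\]
Their theorem treats moduli of size $D$ for any divisor-bounded convolution having a Siegel--Walfisz factor of length between $\exp(\LL^\eps)$ and $D^{-11/12}x^{17/36-\eps}$.

\begin{proof}[Proof of Proposition \ref{rough}]
Let $\nu$ be a small absolute constant, chosen below, and take $K$ as in (B). Put $w=\exp(\LL^{0.1})$. Let $F$ be the indicator of the integers $2u$ such that all prime factors of $u$ lie in $(w,x^\delta]$. It has the invariance required in (B). Set
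\[
a(n)=F(n-1)\WW(n-1)1_{x<n-1\le2x},\qquad Z=\sum_na(n).
\]
The sequence $a$ is nonnegative, bounded and supported on odd integers.

\emph{Step 1: $Z\gg x/\LL$.} Fix an integer $r\ge2/\delta$. Choose $p_i\in\mathcal P_i$ and primes $\ell_1,\dots,\ell_{r-1}\in(x^{1/(r+1)},x^{1/r}]$. Then choose a prime $\ell_r\in(y,2y]$, where $y=x/(2p_1\cdots p_K\ell_1\cdots\ell_{r-1})$. We have $x^{1/r-o(1)}\le\ell_r\le x^\delta$. So $h=2p_1\cdots p_K\ell_1\cdots\ell_r$ lies in $(x,2x]$ and satisfies $F(h)\WW(h)\ge1$. Each $h$ arises at most $r!$ times. The estimates of Chebyshev and Mertens give $\gg x/\LL$ choices.

\emph{Step 2: level of distribution.} For odd $d$, write $\sum_{d\mid n}a(n)=Z/\varphi(d)+r_d$. We claim that
\begin{equation}\label{typeI}
\sum_{d\le x^{0.504},\ d\text{ odd}}|r_d|\ll x\LL^{-5}.
\end{equation}
In (FR) take
\[
\alpha(m)=F(m)\,2^{-\omega_1(m)}V_1^{-1}\prod_{i\ge2}2^{1-\omega_i(m)}\omega_i(m)/V_i.
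\]
Then $c(h)=F(h)\WW(h)$ unless $\ell^2\mid h$ for some $\ell\in\mathcal P_1$. There are $O(x/w)$ such $h\le2x$, and for them both sides are $O(\LL)$. By Cauchy--Schwarz and the mean square of the divisor function, their total effect on (FR) is $O(xw^{-1/2}\LL^{O(1)})$. For odd $d\le x$, only $O(x\LL/w)$ integers $h\le2x$ have $F(h)=1$ and $(h,d)>1$. So the coprimality condition can be dropped, and \eqref{typeI} follows.

\emph{Step 3: sieving.} Put $z=x^\nu$, let $\theta(n)=1_{P^-(n)>z}$, and let $\mathfrak S=2\prod_{\ell>2}(1-(\ell-1)^{-2})$. Suppose that $m\le3\sqrt x$, $\theta(m)=1$ and $\xi\in\{W,z\}$. Then $\varphi(m)\sim m$. The fundamental lemma of the sieve \cite[Chapter 6]{IK}, at level $x^{0.003}$, gives
\begin{equation}\label{FL}
\sum_{P^-(k)>\xi}a(mk)=\frac{\mathfrak SZV(\xi)}m\big(1+O(e^{-0.003\LL/\log\xi})+o(1)\big)+O\Big(\sum_d|r_{md}|\Big).
\end{equation}
The implied constants are absolute, and $d\le x^{0.003}$ runs over odd integers with $P^+(d)\le\xi$. The product $md$ determines $m$ and $d$. So by \eqref{typeI} the remainders total $o(Z)$ when summed over $m$ with weights $O(\LL)$.

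Now expand $\theta(n)\log n=\sum_{mk=n}\Lambda(m)\theta(m)\theta(k)$. Proper prime powers $m$ contribute $O(x\LL/z)$ to the sum against $a(n)$. Therefore
\begin{equation}\label{cheb}
\sum_pa(p)\log p\ge S_0-S_1-S_2-o(Z),
\end{equation}
where
\begin{gather*}
S_0=\sum_na(n)\theta(n)\log n,\qquad S_1=\sum_{z<p\le\sqrt x}\log p\sum_k\theta(k)a(pk),\\
S_2=\sum_{z<k\le3\sqrt x}\theta(k)\sum_pa(pk)\log p.
\end{gather*}
Put $v=1+1/(2\nu)$, and let $\gamma$ be Euler's constant. By \eqref{FL} and Mertens' theorems,
\begin{equation}\label{S01}
S_0-S_1=\mathfrak SZ\big(e^{-\gamma}v+O(\nu^{-1}e^{-0.003/\nu})+o(1)\big).
\end{equation}

\emph{Step 4: the sum $S_2$.} We claim that
\[
S_2=\frac1{V(W)}\sum_{z<k\le3\sqrt x}\theta(k)\sum_{P^-(m)>W}a(mk)+O(x\LL^{-4}).
\]
To bound the difference, split the range of $k$ into $O(\LL^7)$ intervals, each contained in some $(H,H(1+\LL^{-6})]$ with $H\ge z$. On each one, replace the condition $x<mk-1\le2x$ by $x/H<m\le2x/H$. For each $k$ this changes $O(x\LL^{-6}/k)$ terms of size $O(\LL)$, at a total cost of $O(x\LL^{-4})$. By (B) and partial summation in $m$, each interval then contributes $O(x\LL^{-11})$. This proves the claim.

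Let $\omega$ be Buchstab's function \cite[Chapter III.6]{Te}. Apply \eqref{FL} with $\xi=W$, and then Buchstab's asymptotic formula with partial summation. We obtain
\[
\frac{S_2}{\mathfrak SZ}=\sum_{z<k\le3\sqrt x}\frac{\theta(k)}k+o(1)=\int_1^{v-1}\omega(y)\,dy+o(1)=v\omega(v)-1+o(1).
\]
It is classical that $v(\omega(v)-e^{-\gamma})\to0$ as $v\to\infty$. So for a small enough fixed $\nu$, \eqref{cheb} and \eqref{S01} give $\sum_pa(p)\log p\ge\mathfrak SZ/2$. Hence there are $\gg x/\LL^2$ primes $p\le2x+1$ with $F(p-1)=1$. Replacing $x$ by $x/3$ completes the proof.
\end{proof}

\begin{proposition}\label{pairAP}
Fix $M$, and fix an odd prime or Carmichael number $m$. For large $x$ there are a robust pair $(Q,P)$ and $h\in\langle P\rangle$ with the following property. For every $P$-product $n\equiv h\pmod Q$, the number $mn$ is a Carmichael number congruent to $m\bmod M$.
\end{proposition}

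\begin{proof}
Put $s=M(m-1)$, which is even. Let $\mathcal S$ be the set of primes in $(\LL^{100},U]$. For large $x$ none of them divides $sm$. Let $P_1$ consist of the primes $p=2u+1$ of Proposition \ref{rough} that lie in $\RR$ and have $u$ squarefree. We still have $|P_1|\gg x/\LL^2$.

Choose $Q$ as in Lemma \ref{random}. Let $Y$ count the $p\in P_1$ with $p-1\mid Q$. For $\ell\in\mathcal S$, let $Y_\ell$ count those among them with $\ell\mid p-1$. As before,
\[
\E[1_{Q\text{ good}}Y]\ge(U^{-1}-U^{-2})|P_1|\gg xU^{-1}\LL^{-2}.
\]
Two primes $2u+1$ and $2u'+1$ are both counted by $Y$ with probability $[u,u']^{-\delta}$. Writing $g=(u,u')$, we get
\[
\E Y_\ell^2\le\sum_{\ell\mid g}g^{-\delta}\Big(\sum_{v\le x/g}v^{-\delta}\Big)^2\ll x^2U^{-2}\ell^{-3/2}.
\]
Hence $\E\max_\ell Y_\ell\le(\sum_\ell\E Y_\ell^2)^{1/2}\ll xU^{-1}\LL^{-25}$. It follows that $1_{Q\text{ good}}Y-\LL^2\max_\ell Y_\ell$ has expectation at least $xU^{-2}$. So we can fix a good $Q=Q_1$ for which
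\[
Y\ge xU^{-2},\qquad Y_\ell\le Y/\LL^2\quad(\ell\in\mathcal S).
\]

Start with $Q=Q_1$ and $P=\{p\in P_1:p-1\mid Q_1\}$. Perform either of the following operations for as long as one is possible.
\begin{enumerate}
\item[(a)] If $(*)$ fails, prune $P$.
\item[(b)] If a character mod $Q$ is identically $1$ on $P$ and its conductor is divisible by some $\ell\in\mathcal S$, replace $Q$ by $Q/\ell$ and delete from $P$ the primes with $\ell\mid p-1$.
\end{enumerate}
Both operations preserve the conditions $s\mid Q\mid Q_1$ and $p-1\mid Q$ for $p\in P$. Operation (a) strictly shrinks the group generated mod $Q_1$ by the quotients $p/p'$, and (b) does not enlarge it. So (a) occurs at most $3U$ times.

Suppose that (b) occurs $r=\lfloor\LL\rfloor$ times, with characters $\chi_i$ and primes $\ell_i$. At that moment $|P|\ge(1-3/U-1/\LL)Y\ge Y/2$, and all the $\chi_i$ are identically $1$ on $P$. The prime $\ell_i$ divides the conductor of $\chi_i$ but not that of any later character. So the $\chi_i$ generate a group of at least $2^r>U^{19}$ characters mod $Q_1$. This contradicts Lemma \ref{arc}(ii).

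The process therefore stops with $|P|\ge Y/2$. The final pair $(Q,P)$ is robust, and every character mod $Q$ that is trivial on $\langle P\rangle$ has conductor dividing $s$. Thus $\langle P\rangle$ contains the class $h$ defined by
\[
h\equiv1\pmod s,\qquad mh\equiv1\pmod{Q/s}.
\]
Let $n\equiv h\pmod Q$ be a $P$-product. Then $mn$ is odd, squarefree and composite, and $mn\equiv m\pmod M$. If $p\mid m$, then $p-1\mid m-1\mid mn-1$. If $p=2u+1$ divides $n$, then $u$ is odd and $u\mid Q/s$, so $2u\mid mn-1$. Korselt's criterion applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take an odd prime or Carmichael number $m\equiv a\pmod M$. When $(a,M)=1$, Dirichlet's theorem supplies one. Propositions \ref{pairAP} and \ref{count} give $C(mX;M,a)\ge X^{1-40\delta}$ for all large $X$. Finally, $\delta$ can be arbitrarily small.
\end{proof}

\section{Short intervals}\label{sSI}

\begin{proposition}[uses (C)]\label{short}
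Let $0<\eps<1/2$ and suppose also that $\delta\le\eps/10^4$. Let $(Q,P)$ be a robust pair, $h\in\langle P\rangle$, $X=\exp(U^{58})$ and $X^{1/2+\eps}\le Y\le X$. At least $YX^{-64\delta}$ $P$-products $n\in(X,X+Y]$ satisfy $n\equiv h\pmod Q$.
\end{proposition}

The first assertion of Theorem \ref{t4} follows from this and Proposition \ref{pair}, with $h=1$. For the second, use Proposition \ref{pairAP} instead, and replace $X,Y,\eps$ by $X/m,Y/m,\eps/2$.

\begin{proof}
Let $p,p'$ be independent and uniform in $P$. Let $\mu$ and $\sigma^2$ be the mean and variance of $\log p$, so that $\LL/2\le\mu\le\LL$ and $\sigma\le\LL$. For $\chi\bmod Q$ and real $\tau$, define $f(\chi,\tau)=\E\,\chi(p)p^{i\tau}$ and
\[
D(\chi,\tau)=(1-|f(\chi,\tau)|^2)^{1/2}=\big(\tfrac12\E|\chi(p)p^{i\tau}-\chi(p')p'^{\,i\tau}|^2\big)^{1/2}.
\]
The last expression shows that $D(\chi\chi',\tau+\tau')\le D(\chi,\tau)+D(\chi',\tau')$. Let $\chi_0$ be the principal character, and let $\GG$ be the group of characters that are constant on $P$.

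\emph{Step 1: large values.} By (C) and the partial fraction expansion of $L'/L$, we have $(L'/L)(s,\chi)\ll\log(Q(|\Im s|+2))$ on $\Re s=8/9$. Move the Mellin integral of $-(L'/L)(s-i\tau,\chi)\Gamma(s)x^s$ to that line. For $|\tau|\le2X^2$ this gives
\begin{equation}\label{qrh}
\sum_n\Lambda(n)\chi(n)n^{i\tau}e^{-n/x}\ll1_{\chi=\chi_0}\,xe^{-|\tau|}+x^{9/10}.
\end{equation}
Call a family of pairs $(\chi,\tau)$ \emph{separated} if any two members with the same $\chi$ have values of $\tau$ at least $1$ apart. Suppose that $R$ separated pairs satisfy $|\tau|\le X^2$ and $|f|\ge\alpha\ge x^{-1/25}$. Apply Cauchy--Schwarz as in Lemma \ref{few}, majorize $1_P(n)$ by $\Lambda(n)e^{-n/x}$, and use \eqref{qrh}. We get $R^2\alpha^2|P|^2\ll|P|(Rx+R^2x^{9/10})$. Since $x^{9/10}=o(\alpha^2|P|)$,
\begin{equation}\label{LV}
R\ll U^5\alpha^{-2}.
\end{equation}

\emph{Step 2: a lower bound for $D$.} First we show that
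\begin{equation}\label{arch}
U^{-7}|\tau|\le D(\chi_0,\tau)\le\sigma|\tau|\qquad(|\tau|\le1).
\end{equation}
The upper bound is immediate. For the lower bound, some interval $(y,ey]$ contains at least $|P|/\LL$ primes of $P$. For each $p$, only $O(xU^{-6})$ primes $p'\le x$ have $|\log(p/p')|<U^{-6}$. So $U^{-6}\le|\log(p/p')|\le1$ with probability at least $1/(2\LL^2)$. This proves \eqref{arch}, and shows that $\sigma\ge U^{-7}$.

Put $\tau_0=U^{-20}$ and $\mathfrak M=\GG\times[-\tau_0,\tau_0]$. We claim that
\begin{equation}\label{minor}
D(\chi,\tau)\ge U^{-27}\qquad\text{if }|\tau|\le X\text{ and }(\chi,\tau)\notin\mathfrak M.
\end{equation}
Suppose that $D(\chi,\tau)<U^{-27}$ and $|\tau|\le X$. By subadditivity, the $J$ pairs $(\chi^j,j\tau)$ with $1\le j\le J$ all have $|f|\ge1/2$. By \eqref{LV} they are not separated. So for some $1\le j<J$ we have $\chi^j=\chi_0$ and $|j\tau|<1$. By \eqref{arch},
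\[
U^{-7}|j\tau|\le D(\chi_0,j\tau)\le jD(\chi,\tau),
\]
and hence $|\tau|\le\tau_0$. It follows that $D(\chi,0)\le D(\chi,\tau)+\sigma\tau_0\le U^{-19}$. If $\chi$ were not constant on $P$, then $(*)$ and $\chi^j=\chi_0$ would give $D(\chi,0)^2\ge\frac12U^{-2}(4/J)^2\ge U^{-14}$. So $\chi\in\GG$, which proves \eqref{minor}. The same argument with $\tau=0$ shows that every $\chi\in\GG$ has order less than $J$.

\emph{Step 3: the number of factors.} Fix $p_0\in P$. The values $\chi(p_0)$ with $\chi\in\GG$ form a cyclic group, of some order $b<J$. Write $h$ as a product mod $Q$ of $t_0$ elements of $P$, allowing repetitions. Choose $t\equiv t_0\pmod b$ with
\[
0\le t\mu-\log X\le J\LL.
\]
Then $\chi(h)=\chi(p_0)^t$ for all $\chi\in\GG$. Moreover,
\begin{equation}\label{tsize}
t\asymp U^{58}/\LL,\qquad x^t\ge X,\qquad t/|P|\le U^{63}/x.
\end{equation}

Fix a nonzero smooth function $g$ with $0\le g\le1$, supported in $(0,1/2)$. Put $\widehat g(\tau)=\int g(y)e^{-i\tau y}dy$ and $T=X/Y$. For $r\in\{t-2,t\}$, let $n_r$ be a product of $r$ independent uniform elements of $P$. For a unit $c\bmod Q$ and real $\xi$, put
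\[
E_r(c,\xi)=\E\big[1_{n_r\equiv c\ (Q)}\,g(T(\log n_r-\xi))\big].
\]
Fourier inversion gives
\begin{equation}\label{fourier}
2\pi T\varphi(Q)E_r(c,\xi)=\sum_{\chi\bmod Q}\overline\chi(c)\int_{\mathbb R}\widehat g(\tau/T)e^{-i\tau\xi}f(\chi,\tau)^r\,d\tau.
\end{equation}

\emph{Step 4: the complement of $\mathfrak M$.} We show that it contributes $O(e^{-U})$ to \eqref{fourier}. Put $T_1=X^{(1-\eps)/2}\ge TX^{\eps/2}$. By the rapid decay of $\widehat g$, the range $|\tau|>T_1$ contributes $O(1/X)$.

Next consider the pairs with $|\tau|\le T_1$ and $|f|\ge x^{-1/25}$. By \eqref{LV}, applied to a maximal separated family, their total measure (summed over $\chi$) is at most $x$. Outside $\mathfrak M$, \eqref{minor} gives $|f|^r\le\exp(-rU^{-54}/2)\le e^{-U^3}$. So these pairs contribute $O(xe^{-U^3})$.

For the remaining pairs put $j=\lceil(1-\eps)t/2\rceil$, so that $x^j\ge T_1$ and $r-2j\ge\eps t/2$. The function $f(\chi,\tau)^j$ is a Dirichlet polynomial of length $x^j$. The sum of the squared moduli of its coefficients is at most $j!/|P|^j\le(U^{63}/x)^j$. The mean value theorem \cite[Theorem 9.1]{IK} gives $\int_{-T_1}^{T_1}|f|^{2j}d\tau\ll U^{63j}$. Since $|f|<x^{-1/25}$ on these pairs, they contribute
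\[
\ll QU^{63t}x^{-\eps t/50}\le Qx^{-\eps t/100}\ll e^{-U}.
\]

\emph{Step 5: the main term.} On $\mathfrak M$, Taylor expansion gives
\[
f(\chi,\tau)=\chi(p_0)\exp\big(i\mu\tau-\sigma^2\tau^2/2+O(|\tau|^3\LL^3)\big).
\]
Our parameters satisfy $t\tau_0^3\LL^3=o(1)$, $\tau_0|t\mu-\log X|=o(1)$ and $\tau_0\sigma\sqrt t\to\infty$. So when $(r,c,\xi)=(t,h,\log X)$, the integrand in \eqref{fourier}, including the factor $\overline\chi(c)$, equals
\[
(\widehat g(0)+o(1))\,e^{-t\sigma^2\tau^2/2}
\]
uniformly on $\mathfrak M$. For every choice of $(r,c,\xi)$ it is $O(e^{-r\sigma^2\tau^2/2})$ there. Put $\Delta=|\GG|/(T\varphi(Q)\sigma\sqrt t)$. Since $e^{-U}\sigma\sqrt t=o(1)$, we conclude that
\[
E_t(h,\log X)\gg\Delta,\qquad \sup_{c,\xi}E_{t-2}(c,\xi)\ll\Delta.
\]

Tuples with a repeated prime contribute at most $t^2|P|^{-1}\sup E_{t-2}=o(\Delta)$ to $E_t(h,\log X)$. Every other contributing tuple gives a $P$-product $n\equiv h\pmod Q$ with $X<n\le Xe^{Y/(2X)}\le X+Y$. By \eqref{tsize}, each such $n$ occurs with probability
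\[
t!/|P|^t\le(U^{63}/x)^t\le X^{-1+63\delta}.
\]
Finally, $\Delta\ge e^{-3U}Y/X$. The number of these $n$ is therefore $\gg e^{-3U}YX^{-63\delta}$, and so it exceeds $YX^{-64\delta}$ for large $x$.
\end{proof}

\begin{thebibliography}{AGP}
\bibitem[AGP]{AGP} W. R. Alford, A. Granville and C. Pomerance, \emph{There are infinitely many Carmichael numbers}, Ann. of Math. 139 (1994), 703--722.
\bibitem[BS]{BS} R. C. Baker and W. M. Schmidt, \emph{Diophantine problems in variables restricted to the values 0 and 1}, J. Number Theory 12 (1980), 460--486.
\bibitem[Er]{Er} P. Erd\H os, \emph{On pseudoprimes and Carmichael numbers}, Publ. Math. Debrecen 4 (1956), 201--206.
\bibitem[FR]{FR} \'E. Fouvry and M. Radziwi\l\l, \emph{Level of distribution of unbalanced convolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 537--568.
\bibitem[GP]{GP} A. Granville and C. Pomerance, \emph{Two contradictory conjectures concerning Carmichael numbers}, Math. Comp. 71 (2002), 883--908.
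\bibitem[GR]{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic nonresidues}, in: Analytic Number Theory, Birkh\"auser, 1990, 269--309.
\bibitem[Ha]{Ha} G. Harman, \emph{Watt's mean value theorem and Carmichael numbers}, Int. J. Number Theory 4 (2008), 241--248.
\bibitem[HT]{HT} G. Hal\'asz and P. Tur\'an, \emph{On the distribution of roots of Riemann zeta and allied functions, I}, J. Number Theory 1 (1969), 121--137.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem[La1]{La1} D. Larsen, \emph{Bertrand's postulate for Carmichael numbers}, Int. Math. Res. Not. (2023).
\bibitem[La2]{La2} D. Larsen, \emph{Carmichael numbers in all possible arithmetic progressions}, arXiv:2504.09056.
\bibitem[Li]{Li} J. D. Lichtman, \emph{Primes in arithmetic progressions to large moduli, and shifted primes without large prime factors}, arXiv:2211.09641.
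\bibitem[Ma]{Ma} K. Matom\"aki, \emph{Carmichael numbers in arithmetic progressions}, J. Aust. Math. Soc. 94 (2013), 268--275.
\bibitem[O1]{O1} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, 24 September 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 24 September 2026, github.com/openai/math.
\bibitem[O3]{O3} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, github.com/openai/math.
\bibitem[So]{So} K. Soundararajan, \emph{Smooth numbers in short intervals}, arXiv:1009.1591.
\bibitem[Te]{Te} G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Amer. Math. Soc., 2015.
\bibitem[Wr1]{Wr1} T. Wright, \emph{Infinitely many Carmichael numbers in arithmetic progressions}, Bull. Lond. Math. Soc. 45 (2013), 943--952.
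\bibitem[Wr2]{Wr2} T. Wright, \emph{A conditional density for Carmichael numbers}, Bull. Aust. Math. Soc. 101 (2020).
\end{thebibliography}
\end{document}
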